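\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ow}{\mathfrak o}
\newcommand{\bA}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
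\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Irr}{Irr}

\begin{document}

\title[Exact rates of representation growth]{Exact rates of representation growth for $p$-adic groups of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact open subgroup of a $p$-adic form of $\SL_n$ has polynomial representation growth. We compute the exact degree of this growth for $\SL_2(D)$, for every central division algebra $D$, and for all forms with $n\le 7$. For $n\ge 7$ we prove that the degree is at most $2/7$. We also bound the number of irreducible representations of $\GL_n(\Ow)$ that morph to functors of a given length.
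\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, with ring of integers $\Ow$, uniformizer $\pi$ and residue field of size $q$. Crisp, Meir and Onn introduced functor morphing in \cite{CMO} in order to study the representations of the groups $\GL_n(\Ow/\pi^l)$, and Meir determined its image in \cite{M}. Listing these representations is considered a wild problem, and the basic quantitative question is how many of them there are.

Let $\G$ be an $F$-form of $\SL_n$, with $n\ge2$, and let $G\subseteq\G(F)$ be a compact open subgroup. We write $\alpha(\G)$ for the abscissa of convergence of
$$\zeta_G(s)=\sum_{V\in\Irr(G)}(\dim V)^{-s}.$$
This is the degree of polynomial growth of the number of irreducible representations of dimension at most $x$. It does not depend on $G$ \cite[Corollary 4.5]{LL}.

Larsen and Lubotzky \cite{LL} proved that $\alpha(\G)\ge 2/n$, with equality for the anisotropic groups $\SL_1(D)$. They had expected equality in general, but found that $\alpha(\G)\ge1/15$ for every isotropic group. They attributed the excess to the growth of balls in the Bruhat--Tits building, and left the computation of the precise rate open. The value is $2/n$ for $n=2$ \cite{J}, for $n=3$ \cite{AKOV}, and for $\SL_4$ with $p$ odd \cite{Z}. For $\SL_n$ in general, Aizenbud and Avni \cite{AA} proved $\alpha\le22$, and Budur \cite{B} proved $\alpha<2$. We know of no published exact value for a group with $\alpha(\G)>2/n$.

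We start in Section \ref{sec:prelim} with a lower bound, which follows the heuristic of \cite{LL}.
\begin{lemma}[See Lemma \ref{lem:lower}]
If $D$ is a central division algebra of degree $\delta$ over $F$ and $n=m\delta$, then $\alpha(\SL_m(D))\ge\lfloor m^2/4\rfloor\delta^2/(n^2-1)$.
\end{lemma}

The substance of the paper lies in the upper bounds. They give the main result, proved in Section \ref{sec:main}.
\begin{theorem}\label{thm:main}
Let $\G$ be an $F$-form of $\SL_n$.
\begin{enumerate}
\item If $\G=\SL_2(D)$ for a central division algebra $D$, then
$$\alpha(\G)=\max\Big\{\frac2n,\ \frac{n^2}{4(n^2-1)}\Big\}.$$
\item If $n\le7$ then $\alpha(\G)=2/n$.
\item If $n\ge7$ then $\alpha(\G)\le2/7$.
\end{enumerate}
\end{theorem}
There is no restriction on $p$. Outer forms of $F$-rank at most one have $n\le4$. Together with the anisotropic case, the theorem therefore determines $\alpha(\G)$ for every form of $\SL_n$ of $F$-rank at most one. It also shows exactly where the original expectation of Larsen and Lubotzky fails for the split groups.
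\begin{corollary}\label{cor:split}
The abscissa of $\SL_n(\Ow)$ equals $2/n$ if and only if $n\le7$. For $n\ge8$,
$$\frac14\le\frac{\lfloor n^2/4\rfloor}{n^2-1}\le\alpha(\SL_n)\le\frac27 .$$
\end{corollary}
We expect that $\alpha(\SL_n)=\lfloor n^2/4\rfloor/(n^2-1)$ for $n\ge8$, but we do not prove this.

Here is the method. By the orbit method and resolution of singularities, $\alpha(\G)$ is controlled by an extremal family of matrices $A$ over a field of Laurent series. This step is standard; compare \cite{AKOV} and \cite{CT}. The graph of $\ad A$ degenerates to a Lagrangian subalgebra of the matrices over the dual numbers. Perturbing the family gives a linear inequality for every filtration of this algebra (Section \ref{sec:ineq}). In rank one the radical filtration gives the sharp bound. In general we use the filtration defined by the eigenvectors of a generic element. Lagrangian subalgebras of this kind occur in Stolin's work on rational $r$-matrices \cite{S}. Taking a generic element of a lattice in a loop algebra is an idea of Kazhdan and Lusztig \cite{KL}, and our weights are the Hilbert--Mumford weights of subspaces.

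Section \ref{sec:examples} lists the first values and returns to functor morphing. There we bound the number of irreducible representations of $\GL_n(\Ow)$ in terms of the length of the associated functor.

\section{Preliminaries}\label{sec:prelim}
\subsection{The orbit method}
For a square matrix $A$ over a field with a valuation $v$, put
$$\ell(A)=\max\{-v(\mu)\mid \mu\text{ is a minor of }A\},\qquad d(A)=\ell(\ad A).$$
The empty minor $1$ is included, so both numbers are non-negative. Write $\g$ for the Lie algebra of $\G$, with a fixed $F$-basis, and put $N=n^2-1$.

We use the orbit method in the following form; see \cite{Ho}, \cite[Section 2]{J} and \cite[Section 2]{AKOV}. Let $\fl$ be a Lie lattice in $\g$ or in $\M_n(F)$, multiplied by a sufficiently large power of $p$. The irreducible representations of $\exp\fl$ correspond bijectively to its orbits $\Omega$ on the Pontryagin dual of $\fl$. The character attached to $\Omega$ takes the value $|\Omega|^{-1/2}\sum_{\omega\in\Omega}\omega(X)$ at $\exp X$, for $X\in2\fl$. For $\omega\in\Omega$, the number $|\Omega|$ is the index in $\fl$ of the radical of the form $\omega([-,-])$.

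Identify the dual of $\fl$ with $\g/\fl^*$ by the trace form. The orbit of $A$ then has as many elements as the image of $\ad A:\fl\to\g/\fl^*$, and this is $q^{d(A)}$ up to a bounded factor. Hence $\zeta_{\exp\fl}(2\beta)$ converges if and only if
\begin{equation}\label{eq:integral}
\int_\g q^{-(1+\beta)d(A)}\,dA<\infty .
\end{equation}

\begin{lemma}\label{lem:lower}
We have $\alpha(\G)\ge2/n$. If $\G=\SL_m(D)$ with $\deg D=\delta$, then $\alpha(\G)\ge u/N$, where $u=\lfloor m^2/4\rfloor\delta^2$.
\end{lemma}
\begin{proof}
The rank of $\ad A$ is at most $n^2-n$. So $d\le r(n^2-n)+O(1)$ on $\pi^{-r}\fl$, a set whose volume is a constant times $q^{rN}$. Thus \eqref{eq:integral} fails for $\beta<1/n$.

Now let $\G=\SL_m(D)$ with $m\ge2$. Blocks of sizes $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$ give a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$ with $\dim\g_{\pm1}=u$. Choose a non-empty compact open set $\Omega\subseteq\g$ on which the component $A_1$ has maximal rank. Put
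$$\Omega_r=\{\pi^{-r}A_{-1}+\pi^{-2r}A_0+\pi^{-3r}A_1\mid A\in\Omega\}.$$
Its volume is a constant times $q^{2rN}$. Take a homogeneous basis of $\g$, and consider on $\Omega_r$ a $j\times j$ minor of $\ad$ with rows $I$ and columns $J$. Its valuation is at least $-r(2j+\deg I-\deg J)-O(1)$. The degrees of all the basis vectors sum to zero, so $|\deg I|,|\deg J|\le N-j$. Hence $d\le2rN+O(1)$ on $\Omega_r$.

Conjugation by $1+Y$, with $Y$ in a fixed lattice of $\g_{-1}$, preserves volume and changes $d$ by $O(1)$. The map $Y\mapsto[Y,A_1]$ is injective for $A\in\Omega$. Comparing components of degree zero, we see that the conjugate of $\Omega_r$ can meet $\Omega_r$ only if $|Y|\ll q^{-r}$. So there are $\gg q^{ru}$ disjoint conjugates, and the integral \eqref{eq:integral} is $\gg q^{r(u-2\beta N)}$ for every $r$.
\end{proof}

\subsection{Arcs}
Let $k$ be any field containing $F$. Let $k\{t\}=\bigcup_Mk((t^{1/M}))$ be the field of Puiseux series, with valuation $v$, valuation ring $\cR$ and maximal ideal $\fm$. Let $\cD$ be the $\cR$-span of $t\partial_t$ and of $\Der_F(k)$, the latter acting on coefficients.

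Write $B=\M_m(D)$ for a central simple $F$-algebra of degree $n$. We call $k$ \emph{admissible} if $D\otimes_Fk$ is a division algebra. Purely transcendental extensions of admissible fields are admissible, and every field is admissible when $D=F$.

\begin{definition}
An \emph{arc} over $k$ is an element $A$ of $\g\otimes k\{t\}$ or of $B\otimes k\{t\}$. Write $A^0$ for its traceless part, and put
$$\kappa(A)=\max\{-v(\partial_1A^0\wedge\dots\wedge\partial_NA^0)\mid\partial_1,\dots,\partial_N\in\cD\}\in\Q\cup\{-\infty\}.$$
An arc in $B$ over an admissible field is \emph{$(\beta,\gamma)$-extremal} if it gives equality in
$$\kappa\le(1+\beta)d+\gamma\ell,$$
and this inequality holds for all arcs in $B$ over admissible fields. We take $\gamma=0$, and omit $\ell$, unless $D=F$.
\end{definition}
The numbers $\kappa(A)$ and $d(A)$ depend only on $A^0$. Derivations extend to field extensions, so enlarging $k$ does not decrease $\kappa$.

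\begin{lemma}\label{lem:res}
\begin{enumerate}
\item If $\kappa\le(1+\beta)d$ for all arcs in $\g$, then $\alpha(\G)\le2\beta$. For $\G=\SL_m(D)$ it is enough to consider admissible fields.
\item There is a $(\beta,0)$-extremal arc with $d>0$, for some $\beta$. If $D=F$, there is a $(0,\gamma)$-extremal arc with $\ell>0$, for some $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the affine space $\g$ or $\M_n$. By \cite{Hi} it has a smooth projective compactification $Y$ over $F$ whose boundary $\bigcup E_i$ has simple normal crossings. We can also arrange that the following fractional ideals, all trivial on $W$, are locally principal: the one generated by the minors of $\ad A$, the one generated by the minors of $A$ (when $W=\M_n$), and the one generated by the coefficients of the $N$-form $dA^0$ in a local basis of logarithmic forms. Let $d_i,\ell_i,\kappa_i$ be their pole orders along $E_i$. Then $d_i>0$ when $W=\g$, and $\ell_i>0$ when $W=\M_n$.

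An arc extends to an $\cR$-point of $Y$, meeting $E_i$ to some order $a_i\ge0$. Logarithmic forms take integral values on $\cD$, so
$$d=\sum a_id_i,\qquad\ell=\sum a_i\ell_i,\qquad\kappa\le\sum a_i\kappa_i.$$
The completion of the local ring of $E_i$ is $F(E_i)[[t]]$. This gives an arc whose invariants are exactly $d_i,\ell_i,\kappa_i$.

If $E_i$ has a point over an admissible field $k$, then $F(E_i)$ is admissible. Indeed, $E_i$ is smooth, so $F(E_i)$ embeds in an iterated Laurent series field over $k$, and $D$ remains a division algebra there. Part (2) follows by maximizing $(\kappa_i-d_i)/d_i$ for $W=\g$, or $(\kappa_i-d_i)/\ell_i$ for $W=\M_n$, over those $i$ for which $F(E_i)$ is admissible.

For (1) take $W=\g$ and $\beta'>\beta$. Near a point of the compact manifold $Y(F)$, the integrand of \eqref{eq:integral} for $\beta'$ is comparable to $\prod|y_i|^{(1+\beta')d_i-\kappa_i-1}$. Here the $y_i$ are local equations of the divisors through that point. All the exponents exceed $-1$.
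\end{proof}

\subsection{Weights and lattices}
Let $W$ be a finite-dimensional $k$-space with a basis whose elements have rational degrees. The degree of a vector is the least degree occurring in it, and $W_{\ge j}$ is the space of vectors of degree at least $j$. For a subspace $L$ put
$$L_j=(L\cap W_{\ge j})/(L\cap W_{>j}),\qquad\wt L=\sum_jj\dim L_j.$$
Equivalently, $\wt L$ is the least degree of a non-zero Pl\"ucker coordinate of $L$. So it is a concave function of the degrees, and it is at least the sum of the degrees of the vectors in any basis of $L$.

Now let $K=k((\ep))$ and $\cO=k[[\ep]]$, with valuation $\ord$. A \emph{degree function} on a finite-dimensional $K$-space $W$ has the form $\deg(\sum x_ib_i)=\min(\ord x_i+\la_i)$, for some basis $(b_i)$ and some $\la_i\in\Q$. We say that the basis \emph{splits} it. Any two degree functions are split by a common basis \cite{BT}. A \emph{lattice} is a $k$-subspace lying between $W_{\ge j}$ and $W_{\ge j'}$ for some $j,j'$.
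\begin{definition}
The \emph{energy} of a lattice $L$ is $\cE(L)=\cE_+(L)+\cE_-(L)\ge0$, where
$$\cE_+(L)=\int_0^\infty\dim\frac{W_{\ge j}}{L\cap W_{\ge j}}\,dj,\qquad\cE_-(L)=\int_{-\infty}^0\dim\frac{L}{L\cap W_{\ge j}}\,dj.$$
\end{definition}
Adding to $L$ one dimension in degree $j$ lowers the energy by $j$. Thus, for lattices $L'\subseteq L$,
\begin{equation}\label{eq:energy}
\wt(L/L')=\cE(L')-\cE(L).
\end{equation}

\section{Linear inequalities for extremal arcs}\label{sec:ineq}
Let $A$ be an arc in $B$ over $k$, and put $\bA=B_k[\ep]/(\ep^2)$. Let $\tau(x)$ be the coefficient of $\ep$ in the reduced trace of $x$. The form $\tau(xy)$ is non-degenerate on $\bA$. The group $\bA^\times$ and its Lie algebra act on arcs by
$$g*A=g_0Ag_0^{-1}+f\quad\text{for }g=(1+\ep f)g_0,\qquad\quad\xi\cdot A=[X,A]+Y\quad\text{for }\xi=X+\ep Y.$$
The group action preserves $d$ and $\ell$.

\begin{definition}
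Let $\cZ\subseteq\bA$ be the reduction modulo $\fm$ of the set of integral elements of the form $X+\ep[A,X]$. When $D=F$, let $\cV\subseteq(k[\ep]/\ep^2)^n$ be the reduction of the set of integral vectors of the form $x+\ep Ax$.
\end{definition}
These are the limits of the graphs of $\ad A$ and of $A$, so they have dimensions $n^2$ and $n$. By the Leibniz rule $\cZ$ is a unital subalgebra and $\cV$ is a $\cZ$-submodule. Since $\ad A$ is skew-symmetric, $\cZ=\cZ^\perp$.

The Pl\"ucker coordinates of a graph are, up to sign, the minors. Those that survive in the limit are the ones of least valuation. In particular $d(A)=0$ if $\cZ$ projects onto $B_k$, and $\ell(A)=0$ if $\cV$ projects onto $k^n$. The limits for $g*A$ are $g\cZ g^{-1}$ and $g\cV$.

From now on $A$ is $(\beta,\gamma)$-extremal. Let $h\in\bA^\times$ be an element whose coordinates are new indeterminates. Replacing $A$ by $h*A$ does not decrease $\kappa$, so it preserves extremality. Differentiating along the coordinates of $h$, we see that we may assume
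$$\bA\cdot A\subseteq\cD A.$$
Both $\cD A$ and $\cD A^0$ are free $\cR$-modules of finite rank, and $\cD A^0$ has rank $N$. Define
$$\cT=\{\xi\in\bA\mid(\xi\cdot A)^0\in\fm\cD A^0\},\qquad\cT'=\{\xi\in\bA\mid\xi\cdot A\in\fm\cD A\}.$$

\begin{lemma}\label{lem:T}
We have $\cZ\subseteq\cT'\subseteq\cT$ and $\dim\cT/\cT'\le1$. Moreover $[\cT,\cZ]\subseteq\cZ$ and $\cT'\cV\subseteq\cV$.
\end{lemma}
\begin{proof}
An element $\xi\in\cZ$ has an integral lift $\tilde\xi$ with $\tilde\xi\cdot A=0$, so $\xi\cdot A=(\xi-\tilde\xi)\cdot A\in\fm\cD A$. The surjection $\cD A\to\cD A^0$ splits and its kernel has rank at most one. This gives $\dim\cT/\cT'\le1$.

Suppose that $\xi\cdot A=\partial A$ with $\partial\in\fm\cD$, and let $\tilde x=x+\ep Ax$ be integral. A direct calculation shows that $\xi\tilde x-\partial\tilde x$ lies in the graph of $A$. As $\partial\tilde x$ reduces to zero, $\xi$ preserves $\cV$. The same calculation applies to $\ad A$, where scalars act trivially, and gives $[\cT,\cZ]\subseteq\cZ$.
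\end{proof}

Let $k'\supseteq k$ be admissible, and extend scalars to $k'$. Let $g\in\bA^\times$ and $\la\in\Q^m$. For $x\in D_{k'}$ we give $g(\ep^axe_{ij})g^{-1}$ the degree $a+\la_i-\la_j$. When $D=F$ we give $\ep^a$ times the $i$-th column of $g$ the degree $a+\la_i$. Put
$$\Delta=\{(\partial g)g^{-1}\mid\partial\in\Der_k(k')\}.$$

\begin{proposition}\label{prop:move}
For every subspace $U$ with $\cT\subseteq U\subseteq\cT+\Delta$ we have
$$\beta\wt\cZ+\gamma\Big(\wt\cV-\sum_i\la_i\Big)\le\wt U-\wt\cZ-1.$$
\end{proposition}
\begin{proof}
Let $\theta=ct^\eta$, where $\eta>0$ is a small rational number and $c$ is a new indeterminate, of which we adjoin a suitable root. Let $h\in\bA^\times$ have new indeterminates as coordinates. Put $\theta^\la=\operatorname{diag}(\theta^{\la_i})$ and $\psi(X)=\theta\,\theta^\la X\theta^{-\la}$, and consider
$$A_1=g^{-1}*A,\qquad A_2=\psi(A_1),\qquad A_3=h*A_2.$$
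The graphs for $A_2$ are obtained from those for $A_1$ by multiplying each coordinate of degree $j$ by $\theta^j$. The empty minor is the Pl\"ucker coordinate along $B$, of degree $0$, or along $k'^n$, of degree $\sum\la_i$. For small $\eta$ we therefore get
\begin{equation}\label{eq:dl}
d(A_3)=d(A)-\eta\wt\cZ,\qquad\ell(A_3)=\ell(A)-\eta\Big(\wt\cV-\sum\la_i\Big).
\end{equation}

To bound $\kappa(A_3)$ from below, transport $\cD A_3$ back by $\psi$ and by conjugation with $g_0$ and $h_0$. The result contains two kinds of elements.
\begin{enumerate}
\item[(a)] The elements $\partial A-((\partial g)g^{-1})\cdot A$, where $\partial$ is $t\partial_t$ or an extension to $k'$ of an element of $\Der_F(k)$. They come from derivations that kill $\theta$ and $h$. For $t\partial_t$ we use $t\partial_t-\eta c\partial_c$.
\item[(b)] The elements $\theta^{-j}\xi\cdot A$, for $\xi\in\bA$ homogeneous of degree $j$. They come from differentiating along $h$.
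\end{enumerate}

Let $T$ be $\cD A^0$ with scalars extended, and let $\rho:\bA\to T/\fm T$ be the map $\xi\mapsto(\xi\cdot A)^0$. Its kernel is $\cT$. Let $P\subseteq T/\fm T$ be spanned by the traceless parts of the elements (a). Then $P+\rho(\bA)=T/\fm T$. Taking $\partial\in\Der_k(k')$ shows that $\rho(U)\subseteq P$.

Choose homogeneous elements $\xi_1,\dots,\xi_s$ that form a basis of a complement to $\bigoplus_jU_j$, and hence to $U$. The vectors $\rho(\xi_i)$ are independent, and elements of $P$ complete them to a basis of $T/\fm T$. So $T$ has a basis consisting of the $(\xi_i\cdot A)^0$ and of traceless parts of elements (a). We have $\sum\deg\xi_i=\wt\bA-\wt U=n^2-\wt U$, and $\psi$ has determinant $\theta^N$ on traceless elements. Using (b), we obtain
$$\kappa(A_3)\ge\kappa(A)+\eta(n^2-\wt U)-\eta N=\kappa(A)-\eta(\wt U-1).$$
The arc $A_3$ is defined over an admissible field. The proposition now follows from \eqref{eq:dl} and the extremality of $A$.
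\end{proof}

\begin{remark}\label{rem:conj}
The conclusions of Lemma \ref{lem:T} and Proposition \ref{prop:move} remain true if we move $\cZ,\cV,\cT,\cT'$ simultaneously by an element of $\bA^\times$ defined over $k$. We will use this to put semisimple subalgebras of $\cZ$ in standard position.
\end{remark}

\section{Concrete inequalities from filtrations and a proof of the main theorem}\label{sec:main}
\subsection{The radical filtration in rank one}
\begin{proposition}\label{prop:rankone}
Let $B=\M_2(D)$ and $\beta_n=\max\{1/n,\ n^2/(8(n^2-1))\}$. Then $\kappa\le(1+\beta_n)d$ for all arcs in $B$ over admissible fields.
\end{proposition}
\begin{proof}
Take a $(\beta,0)$-extremal arc with $d>0$. We must show that $\beta\le\beta_n$. By the Wedderburn--Malcev theorem and Remark \ref{rem:conj}, we may assume that $\cZ=S\oplus\operatorname{rad}\cZ$ with $S\subseteq B_k$ semisimple. Since $d>0$, we have $S\ne B_k$. Let $J$ be the image of $\operatorname{rad}\cZ$ in $B_k$.

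Over $\bar k$ write $S=\prod_{i=1}^r\M_{a_i}$, and let $n_i$ be the multiplicity of the $i$-th simple module in $\bar k^n$. We claim that
\begin{equation}\label{eq:rankone}
\beta\Big(n^2-\sum a_i^2\Big)\le\frac12\sum\lfloor n_i^2/4\rfloor+r-1.
\end{equation}
We apply Proposition \ref{prop:move} with $k'=k$ and $U=\cT$, to a grading in which $S$ has degree zero. As $\cZ=\cZ^\perp$, the space $\bA_j/\cZ_j$ is dual to $\cZ_{1-j}$. By Lemma \ref{lem:T}, the space $\cT_j/\cZ_j$ lies in $(\bA_j/\cZ_j)^S$, where the superscript denotes the elements that commute with $S$.

If $J=0$, take $\la=0$. Then $\cZ_0=S$, so $\wt\cZ=n^2-\dim S$ and $\wt\cT-\wt\cZ\le\dim(S^*)^S=r$. This gives \eqref{eq:rankone}.

Suppose that $J\ne0$. Since $D_k$ is a division algebra, $JD_k^2$ is a $D_k$-line. It is killed by $J$ and has an $S$-stable complement. This decomposition gives a grading $B_k=B_{-1/2}\oplus B_0\oplus B_{1/2}$ with $S\subseteq B_0$ and $J\subseteq B_{1/2}$. Then $\operatorname{rad}\cZ\subseteq\bA_{\ge1/2}$, so $\cZ_{-1/2}=0$ and $\cZ_0=S$. By duality,
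$$\dim\cZ_{1/2}=n^2/4,\qquad\dim\cZ_1=n^2/2-\dim S,\qquad\cZ_{3/2}=\bA_{3/2}.$$
Hence again $\wt\cZ=n^2-\dim S$ and $\dim\cT_1/\cZ_1\le r$. Since $S$ is separable, $\cZ_{1/2}^S$ is Lagrangian in $\bA_{1/2}^S=B_{1/2}^S\oplus\ep B_{-1/2}^S$. Over $\bar k$ the centralizer of $S$ is $\prod\M_{n_i}$, so
$$\dim\cT_{1/2}/\cZ_{1/2}\le\dim B_{1/2}^S\le\sum\lfloor n_i^2/4\rfloor.$$
Degrees $j\le0$ contribute at most zero to $\wt\cT-\wt\cZ$. This proves \eqref{eq:rankone}.

If $r=1$ and $a_1=1$, then \eqref{eq:rankone} says that $\beta\le n^2/(8(n^2-1))$. If $r=1$ and $a_1\ge2$, then $n_1\ge2$ and $n^2-a_1^2\ge3n_1^2$, so $\beta\le1/8$. Finally let $r\ge2$. Put $m_i=a_in_i$, and let $r'$ be the number of $i$ with $n_i\ge2$. Then
$$n^2-\sum a_i^2=\sum a_i^2(n_i^2-1)+\sum m_i(n-m_i)\ge\sum(n_i^2-1)+r'+n(r-1).$$
The right side of \eqref{eq:rankone} is at most $\frac18\big(\sum(n_i^2-1)+r'\big)+r-1$. Thus $\beta\le\max\{1/8,1/n\}\le\beta_n$.
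\end{proof}

\subsection{The filtration of a generic element}
We now take $B=\M_n(F)$. Our aim is the following inequality.
\begin{proposition}\label{prop:ell}
Every arc in $\M_n$ satisfies $\kappa\le d+\max\{1,n/7\}\,\ell$.
\end{proposition}
Take a $(0,\gamma)$-extremal arc with $\ell>0$. We may assume that $\gamma>0$ and that $k$ is algebraically closed. Write $1=1_1+\dots+1_r$ as a sum of primitive orthogonal idempotents of $\cZ$. By Remark \ref{rem:conj} we may assume that they are the standard idempotents of diagonal blocks of sizes $n_1,\dots,n_r$.

For $\xi\in\cT$ and $i\ne j$ we have $1_i\xi1_j=1_i[1_i,\xi]1_j\in\cZ$. So each of $\cZ,\cT',\cT$ is the direct sum of its block diagonal part and the off-diagonal part of $\cZ$. Put
$$\bL=\bigoplus_i\M_{n_i}(K),$$
and let $\wh\cZ,\wh\cT',\wh\cT\subseteq\bigoplus\M_{n_i}(\cO)$ be the inverse images of the block diagonal parts. Similarly let $\wh\cV=\bigoplus\wh\cV_i\subseteq\cO^n$ be the inverse image of $\cV=\bigoplus\cV_i$. The form $\tau(xy)$ makes sense on $\bL$, and $\wh\cZ=\wh\cZ^\perp$.

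Each block $\wh\cZ_i=k1_i\oplus J_i$ is a local algebra. The element $\ep1_i$ is orthogonal to itself and to $J_i$, but not to $1_i$. So the lattice
$$\Lambda=\bigoplus_i\Lambda_i,\qquad\Lambda_i=J_i\oplus k\ep1_i,$$
also satisfies $\Lambda=\Lambda^\perp$. Its elements are nilpotent modulo $\ep$. Commutators have trace zero on each block, so Lemma \ref{lem:T} gives $[\wh\cT,\Lambda]\subseteq\Lambda$.

Choose a topological basis $b_1,b_2,\dots$ of $\Lambda$ and indeterminates $y_1,y_2,\dots$. Let $k'$ be an algebraic closure of $k(y_1,y_2,\dots)$. From now on $K=k'((\ep))$, and all the lattices are extended to $k'$. The \emph{generic element} $z=\sum y_ab_a$ satisfies
\begin{equation}\label{eq:generic}
\Lambda=\{\partial z\mid\partial\in\Der_k(k')\}.
\end{equation}
Since $\Lambda_i\supseteq\ep^2\M_{n_i}(\cO)$, the eigenvalues $z_a$ of $z$ on each block are distinct and non-zero. They have positive order.

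Let $\ft=\bigoplus\ft_i$ be the centralizer of $z$ in $\bL$, and let $\fr=\ft^\perp$. Then $\ft=\prod_\nu K_\nu$ with $K_\nu\cong k'((\ep^{1/e_\nu}))$. Write $s_\nu/e_\nu$ for the order of the component $z_\nu$ of $z$. We have $K^n=\bigoplus K_\nu x_\nu$ for suitable vectors $x_\nu$. For rational constants $c_\nu$, to be chosen later, put
$$\deg\Big(\sum f_\nu x_\nu\Big)=\min_\nu(\ord f_\nu+c_\nu).$$
This degree function is split by the columns of some $g\in\prod\GL_{n_i}(\cO)$, with degrees $\la_1,\dots,\la_n$. We will apply Proposition \ref{prop:move} to $g$ and $\la$.

The induced degree function on $\bL$ satisfies $\bL_{\ge j}^\perp=\bL_{>1-j}$. On $\ft$ it is $\min_\nu\ord f_\nu$, whatever the $c_\nu$. Over $\bar K$ the degree function on $K^n$ is split by an eigenbasis of $z$. Indeed, after rescaling, the eigenvectors in $K_\nu$ are related to the powers of $\ep^{1/e_\nu}$ by a Vandermonde matrix of roots of unity. In particular the projections $\pr_\ft$ and $\pr_\fr$ do not lower degrees.

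Define an invertible operator $\Theta$ on $\bL$ by $\Theta\xi=[\xi,z]$ for $\xi\in\fr$, and $\Theta\xi=z\xi$ for $\xi\in\ft$. The orders of its eigenvalues are
$$\sigma_{ab}=\ord(z_a-z_b)\quad(a\ne b),\qquad\sigma_{aa}=\ord z_a,$$
where $a$ and $b$ belong to the same block.

\begin{lemma}\label{lem:vary}
We have $\pr_\ft\Lambda\subseteq z\ft_{\ge0}$ and $\Theta^{-1}\Lambda\subseteq\pr_\fr\Delta+\bL_{\ge0}$. Consequently $z^{-1}\ft_{>1}\subseteq\Lambda$, $\ft_{>1}\subseteq\wh\cZ$, and $1\le s_\nu\le e_\nu$.
\end{lemma}
\begin{proof}
Let $\partial\in\Der_k(k')$ act on coefficients, and consider two operators on $K^n$. The first is $g\circ\partial\circ g^{-1}=\partial-(\partial g)g^{-1}$. The second is $\nabla(\sum f_\nu x_\nu)=\sum(\partial f_\nu)x_\nu$, which equals $\partial-\xi$ for some $\xi\in\bL$. Neither lowers degrees, so $\xi\equiv(\partial g)g^{-1}$ modulo $\bL_{\ge0}$.

The commutator $[\nabla,z]=\partial z-[\xi,z]$ is multiplication by $(\partial z_\nu)_\nu$, which lies in $z\ft_{\ge0}$. The first two claims now follow from \eqref{eq:generic}. The first one implies $\pr_\ft\wh\cZ\subseteq\ft_{\ge0}$. Passing to orthogonal complements gives the next two inclusions, and $\ep\in\Lambda$ gives $s_\nu\le e_\nu$.
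\end{proof}

The next lemma is the central estimate. Write
$$\varphi(\sigma)=\frac{\sigma(1-\sigma)}2=\frac18-\frac{(1-2\sigma)^2}8.$$
\begin{lemma}\label{lem:convex}
We have $\cE(\Lambda)-\cE(\Theta^{-1}\Lambda)\le\sum_{a,b}\varphi(\sigma_{ab})$.
\end{lemma}
\begin{proof}
Decompose $\bL=\bigoplus_\sigma\bL^\sigma$ according to the orders of the eigenvalues of $\Theta$. This decomposition is compatible with the degree function, and $\Theta$ raises degrees on $\bL^\sigma$ by exactly $\sigma$. Let $L_0=\bL_{\ge R}\subseteq\Lambda$, with $R$ large. The operator $\Theta$ maps $\bL^\sigma_{\ge R-\sigma}/\bL^\sigma_{\ge R}$, which has dimension $\sigma\dim_K\bL^\sigma$, isomorphically onto $\bL^\sigma_{\ge R}/\bL^\sigma_{\ge R+\sigma}$. By \eqref{eq:energy},
$$\cE(\Theta L_0)+\cE(\Theta^{-1}L_0)=2\cE(L_0)+\sum\sigma_{ab}^2.$$
The weight of $\Theta^{\pm1}\Lambda/\Theta^{\pm1}L_0$ is the weight of $\Lambda/L_0$ after the degrees on $\bL^\sigma$ are shifted by $\pm\sigma$. By concavity these two weights sum to at most $2\wt(\Lambda/L_0)$. Hence
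\begin{equation}\label{eq:convex}
\cE(\Theta\Lambda)+\cE(\Theta^{-1}\Lambda)\ge2\cE(\Lambda)+\sum\sigma_{ab}^2.
\end{equation}

Next, every lattice $L\subseteq\bL$ satisfies $\cE(L^\perp)-\cE(L)=\frac12[L:L^\perp]$, where the bracket denotes relative dimension. This is clear for $L=\bL_{\ge1/2}$. If we add to $L$ one dimension in degree $j$, then $L^\perp$ loses one in degree $1-j$, and both sides grow by $1$. The general case follows.

Apply this to $L=\Theta^{-1}\Lambda$. The adjoint of $\Theta$ is $\iota\Theta$, where $\iota=\pr_\ft-\pr_\fr$ preserves degrees. So $L^\perp=\iota\Theta\Lambda$, and $[L:L^\perp]=2\ord\det\Theta=2\sum\sigma_{ab}$. We get $\cE(\Theta\Lambda)=\cE(\Theta^{-1}\Lambda)+\sum\sigma_{ab}$. Substituting this in \eqref{eq:convex} proves the lemma.
\end{proof}

Put $u_\nu=\max\{0,e_\nu-2s_\nu\}$. With all sums restricted to the $i$-th block, define
$$C_i=\sum_{a,b}\varphi(\sigma_{ab})+\sum_\nu\frac{u_\nu(u_\nu+1)}{2e_\nu},\qquad\eta_i=\sum_{e_\nu\text{ odd}}\frac1{8e_\nu},\qquad E_i=\cE(\wh\cV_i).$$

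\begin{lemma}\label{lem:master}
For every choice of the constants $c_\nu$,
$$\gamma\sum_i(n_i-E_i)\le r-1+\sum_iC_i-\cE_+(\wh\cT\cap\ft).$$
\end{lemma}
\begin{proof}
Form $\wh U$ by adding to $\wh\cT$ elements of $\Delta$ that give a basis of $(\wh\cT+\Delta+\bL_{\ge0})/(\wh\cT+\bL_{\ge0})$. Then $\cE_+(\wh U)=\cE_+(\wh\cT)$, and Lemma \ref{lem:vary} gives $\cE_-(\wh U)\ge\cE_-(\Theta^{-1}\Lambda)$.

Since $[\wh\cT,z]\subseteq\Lambda$, we have $\pr_\fr\wh\cT\subseteq\Theta^{-1}\Lambda\cap\fr$. Therefore
\begin{align*}
\cE_+(\wh\cT)&\ge\cE_+(\wh\cT\cap\ft)+\cE_+(\Theta^{-1}\Lambda\cap\fr)\\
&\ge\cE_+(\wh\cT\cap\ft)+\cE_+(\Theta^{-1}\Lambda)-\cE_+(\Theta^{-1}\Lambda\cap\ft).
\end{align*}
Here the energy of a lattice of $\ft$ or of $\fr$ is computed in that space. By Lemma \ref{lem:vary}, the lattice $\Theta^{-1}\Lambda\cap\ft$ contains $z^{-2}\ft_{>1}$, and $\cE_+(z^{-2}\ft_{>1})=\sum_\nu u_\nu(u_\nu+1)/(2e_\nu)$. Together with Lemma \ref{lem:convex}, this gives
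$$\cE(\Lambda)-\cE(\wh U)\le\sum_iC_i-\cE_+(\wh\cT\cap\ft).$$

Taking traces shows that the elements of $1_i+J_i$ have degree at most $0$, and those of $\ep1_i+J_i$ have degree at most $1$. So $\wt(\wh\cZ_i/J_i)=0$ and $\wt(\Lambda_i/J_i)=1$, and hence $\cE(\wh\cZ)=\cE(\Lambda)+r$.

Let $U$ be the sum of the image of $\wh U$ in $\bA$ and the off-diagonal part of $\cZ$. By \eqref{eq:energy},
$$\wt U-\wt\cZ=\cE(\wh\cZ)-\cE(\wh U),\qquad\wt\cV-\sum\la_i=n+\cE(\ep\cO^n)-\cE(\wh\cV)\ge n-\sum E_i.$$
The lemma now follows from Proposition \ref{prop:move}.
\end{proof}

\subsection{Estimates for the blocks}
Put $R_i=\{f\in\ft_i\mid f\wh\cV_i\subseteq\wh\cV_i\}$.
\begin{lemma}\label{lem:V}
The constants $c_\nu$ can be chosen so that the following hold for all $i$.
\begin{enumerate}
\item $E_i\le\cE_+(R_i)$.
\item If $n_i\ge2$ then $E_i\le n_i/8-\eta_i$.
\item If $n_i=1$ then $E_i=0$, unless $\cV_i$ is a line other than $k'\ep$, in which case $E_i=1$.
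\end{enumerate}
\end{lemma}
\begin{proof}
The blocks can be treated separately. The bounds in (1) and (2) do not depend on the $c_\nu$. So it is enough to achieve each of them, and to keep the choice with the smaller energy.

Take $x=\sum x_\nu\in\wh\cV_i$ whose components all have the least possible order, and identify $K^{n_i}$ with $\ft_i$ by $x\mapsto1$. Then $R_i\subseteq\wh\cV_i\subseteq(\ft_i)_{\ge0}$. The choice $c_\nu=0$ gives (1) and (3).

Let $n_i\ge2$. We first show that $\ep\cV_i\subseteq\cV_i$. Take $y\in\cV_i$ and a row vector $w$ with $\tau(w\cV_i)=0$. The matrix $yw$ is orthogonal to $1_i\cZ1_i$, so it belongs to this local algebra. It is not invertible, so it is nilpotent. Its trace therefore vanishes modulo $\ep$, which says that $\tau(w\ep y)=0$. Thus $\ep y\in\cV_i$.

It follows that $\Lambda_i\wh\cV_i\subseteq\wh\cV_i$. By Lemma \ref{lem:vary}, the lattice $\wh\cV_i$ is the inverse image of a $z$-stable subspace $W$ of
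$$Q=(\ft_i)_{\ge0}/z^{-1}(\ft_i)_{>1}.$$
Fix $\nu$, and write $e=e_\nu$, $s=s_\nu$ and $b=e-s+1$. The corresponding summand of $Q$ has dimension $b$. It has a Jordan basis for $z$ consisting of strings $\ep^{a/e}z^j$, $0\le j<L$. Here $0\le a<\min\{s,b\}$, and $L$ is determined by
$$a+a'+Ls=e,\qquad0\le a'<s.$$
Choose $c_\nu=-(e-s)/(2e)$, so that the degrees of these basis vectors are symmetric about zero. The positive degrees sum to $\lfloor b^2/4\rfloor/(2e)$. By \eqref{eq:energy},
\begin{equation}\label{eq:Ei}
E_i=\sum_\nu\frac{\lfloor b_\nu^2/4\rfloor}{2e_\nu}-\wt W.
\end{equation}

Give the $j$-th vector of a string of length $L$ the auxiliary degree $\deg'=(j+\frac12)/L-\frac12$. We claim that the corresponding weight $\wt'W$ is non-negative. Choose a Jordan basis of $W$. The $j$-th vector of one of its strings, of length $\mu$, lies in $z^jQ\cap\ker z^{\mu-j}$. So it only involves basis vectors of $Q$ whose position $j'$ and string length $L$ satisfy $j'\ge j$ and $L-j'\le\mu-j$. Its auxiliary degree is therefore at least $(j+\frac12)/\mu-\frac12$. These numbers sum to zero along the string, which proves the claim.

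On the basis vector $\ep^{a/e}z^j$ we calculate
$$\deg'-\deg=\frac{a'(\frac12+\deg')-a(\frac12-\deg')}e\le\frac{a'(\frac12+\deg')}e.$$
The right side is non-negative, and its sum along the string is $a'L/(2e)$. The number $a'$ takes each value in $\{0,\dots,\min\{s,b\}-1\}$ once, and $L$ is a non-increasing function of $a'$. Since $\sum L=b$, we get $\sum a'L\le b(s-1)/2$. Comparing Pl\"ucker coordinates now gives
$$-\wt W\le\wt'W-\wt W\le\sum_\nu\frac{b_\nu(s_\nu-1)}{4e_\nu}.$$
So the contribution of $\nu$ to \eqref{eq:Ei} is at most $\lfloor e^2/4\rfloor/(2e)$ if $s=1$, and at most $(e^2-(s-1)^2)/(8e)$ if $s\ge2$. In both cases it is at most $\lfloor e^2/4\rfloor/(2e)$, and these numbers sum to $n_i/8-\eta_i$.
\end{proof}

\begin{lemma}\label{lem:C}
If $n_i\le6$ then $C_i\le n_i-1$. If $n_i\ge7$ then $C_i\le n_i^2/8+\eta_i$.
\end{lemma}
\begin{proof}
If $n_i=1$ then $\Lambda_i=\ep\cO$ and $C_i=\varphi(1)=0$. In general, call an eigenvalue $z_a$ \emph{low} if $\ord z_a<1/2$. Its leading term then has at least three Galois conjugates. So the number $\mu$ of eigenvalues in the block with the same leading term is at most $n_i/3$.

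We assign to a low $z_a$ the pair $(a,a)$, the pairs $(a,b)$ for which $z_b$ has a different leading term, and the pairs $(b,a)$ for which $z_b$ is not low. No pair is assigned twice, and each pair assigned to $z_a$ has $\sigma\le\ord z_a$. If every low eigenvalue receives at least $h$ pairs, then
\begin{equation}\label{eq:C}
C_i-\frac{n_i^2}8\le\sum_\nu\Big(\frac{u_\nu(u_\nu+1)}{2e_\nu}-\frac{hu_\nu^2}{8e_\nu}\Big).
\end{equation}
We can always take $h=n_i+1-\lfloor n_i/3\rfloor$. This is at least $4$ for $n_i\ge4$, and at least $7$ for $n_i\ge8$.

We can take $h=7$ for $n_i=7$ as well. This is clear if $\mu=1$. If $\mu=2$, the conjugates of the leading term account for six eigenvalues. The seventh then lies in $K$, so it is not low and supplies one more pair.

For $h=7$ the summand in \eqref{eq:C} is $u_\nu(4-3u_\nu)/(8e_\nu)$. It is positive only when $u_\nu=1$. In that case it equals $1/(8e_\nu)$ and $e_\nu$ is odd. This proves the second statement.

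If $n_i=2$ there are no low eigenvalues, and $C_i\le1/2$. If $3\le n_i\le6$, the sum in \eqref{eq:C} is at most $1/3$. For $n_i=3$ this is immediate. For $n_i\ge4$ only fields with $e_\nu\ge3$ contribute, each at most $(e_\nu-2)/(2e_\nu)$. Finally, $n_i^2/8+1/3\le n_i-1$ in this range.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ell}]
Choose the $c_\nu$ as in Lemma \ref{lem:V}. We must show that $\gamma\le\max\{1,n/7\}$. If $r=1$ and $n\ge7$, the last three lemmas give
$$\gamma\,(7n/8+\eta_1)\le n^2/8+\eta_1,$$
and so $\gamma\le n/7$.

In the remaining cases we use the last term in Lemma \ref{lem:master}. The lattice $\wh\cT'\cap\ft$ contains $\ft_{>1}$, has codimension at most one in $\wh\cT\cap\ft$, and is contained in $\bigoplus R_i$. Hence
$$\cE_+(\wh\cT\cap\ft)\ge\sum\cE_+(R_i)-1\ge\sum E_i-1.$$
This gives
\begin{equation}\label{eq:final}
\gamma\sum_i(n_i-E_i)\le\sum_i(C_i+1-E_i).
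\end{equation}
Each $n_i-E_i$ is non-negative. If all of them vanished, then $\cV$ would project onto $k'^n$ by Lemma \ref{lem:V}, contrary to $\ell>0$. It is therefore enough to show that
\begin{equation}\label{eq:block}
C_i+1-E_i\le\max\Big\{1,\frac{n_i+1}7\Big\}(n_i-E_i),
\end{equation}
because in the remaining cases $n_i\le6$ or $n_i<n$.

For $n_i\le6$, inequality \eqref{eq:block} follows from Lemma \ref{lem:C}. Let $n_i\ge7$. Using $E_i\le n_i/8-\eta_i$, and then $\eta_i\le n_i/8$, we get
$$\frac{n_i+1}7(n_i-E_i)+E_i\ge\frac{n_i^2}8+\frac{n_i}4+\frac{\eta_i}7\ge\frac{n_i^2}8+\eta_i+\frac{n_i}7\ge C_i+1.\qedhere$$
\end{proof}

We can now prove the main theorem.
\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Lemma \ref{lem:lower}, Lemma \ref{lem:res} and Proposition \ref{prop:rankone}.

Let $\G$ be arbitrary and let $A$ be an arc in $\g$. After passing to an algebraic closure of $k$, we can view $A$ as an arc in $\M_n$, with eigenvalues $a_1,\dots,a_n\in k\{t\}$. We claim that
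$$d(A)\ge\sum_i\ell(A-a_i).$$
Both sides are invariant under $\GL_n(\cR)$, so to prove this we may assume that $A$ is upper triangular. With respect to the decomposition of $\M_n$ into columns, $\ad A$ is then block triangular with diagonal blocks $A-a_i$. A product of minors of the diagonal blocks is a minor of $\ad A$, and the claim follows.

So some eigenvalue $a$ satisfies $\ell(A-a)\le d(A)/n$. Proposition \ref{prop:ell}, applied to $A-a$, gives
$$\kappa(A)\le\big(1+\max\{1/n,1/7\}\big)\,d(A).$$
By Lemma \ref{lem:res} we get $\alpha(\G)\le\max\{2/n,2/7\}$. Together with Lemma \ref{lem:lower}, this proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:split}]
Combine the theorem with Lemma \ref{lem:lower} for $D=F$, and note that $\lfloor n^2/4\rfloor/(n^2-1)>2/n$ for $n\ge8$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{The groups $\SL_2(D)$}
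Let $D$ have degree $\delta$. Theorem \ref{thm:main} gives the following values.
$$\begin{array}{c|ccccc|c}
\delta&1&2&3&4&5&\delta\ge4\\ \hline
\alpha(\SL_2(D))&1&1/2&1/3&16/63&25/99&\delta^2/(4\delta^2-1)
\end{array}$$
The answer depends neither on $F$ nor on the Hasse invariant of $D$. For $\delta\le3$ it agrees with the value for the anisotropic forms of $\SL_{2\delta}$. For $\delta\ge4$ it is strictly larger, and the orbits that meet the sets $\Omega_r$ of Lemma \ref{lem:lower} already account for the full rate of growth. The values are all different, so the abscissa determines the degree of $D$.

\subsection{Functor morphing for $\GL_n(\Ow)$}
The additive functors from finite free modules over a finite quotient $R$ of $\Ow$ to finite abelian groups are the functors $P\otimes_R-$, with $P$ a finite $R$-module. So an irreducible representation $V$ of $\GL_n(R)$ morphs, in the sense of \cite{CMO,M}, to a functor of length at most $l$ exactly when $V$ occurs in the permutation representation on $P^n$ for some $P$ of length at most $l$. Let $a_n(l)$ be the number of irreducible representations of $\GL_n(\Ow)$ with this property for some $R$.

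\begin{proposition}
For every $\gamma>\max\{1,(n+1)/7\}$ we have $a_n(l)\ll q^{\gamma l}$ as $l\to\infty$.
\end{proposition}
\begin{proof}
Define $\kappa'$ in the same way as $\kappa$, using $n^2$ derivatives of $A$ itself. Lemma \ref{lem:res}(2) holds for $\kappa'$ in the case $\beta=0$. Proposition \ref{prop:move} holds with $\cT'$ in place of $\cT$ and without the term $-1$, since $\psi$ has determinant $\theta^{n^2}$ on $\M_n$. The same two changes in Lemma \ref{lem:master} lead directly to \eqref{eq:final}. By \eqref{eq:block},
$$\kappa'\le d+\max\{1,(n+1)/7\}\,\ell.$$
As in the proof of Lemma \ref{lem:res}(1), it follows that $\int_{\M_n(F)}q^{-d(A)-\gamma\ell(A)}\,dA$ converges.

Let $\fl=p^c\M_n(\Ow)$, with $c$ large. Suppose that $V$ occurs in the permutation representation on $P^n$. Then $V$ has a non-zero vector fixed by the stabilizer of some point $x\in P^n$. Let $I$ be the left ideal of matrices whose rows lie in the kernel $L$ of $x:\Ow^n\to P$. Put $\mathfrak h=2\fl\cap I$. The stabilizer contains $1+\mathfrak h=\exp\mathfrak h$.

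Averaging the character formula over $\mathfrak h$, we see that the orbit of some constituent of $V|_{\exp\fl}$ contains a character that is trivial on $\mathfrak h$. Up to a bounded summand and a fixed scalar factor, it is represented by a matrix whose columns lie in the dual lattice of $L$. As $L$ has colength at most $l$, we have $\ell\le l+O(1)$ on this orbit. The number of such orbits is
$$\ll\int_{\ell(A)\le l+O(1)}q^{-d(A)}\,dA\ll q^{\gamma l}.$$
Each irreducible representation of $\exp\fl$ lies under boundedly many irreducible representations of $\GL_n(\Ow)$, and the proposition follows.
\end{proof}

\end{document}
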